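\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{\mathbb A}\def\C{\mathbb C}\def\F{\mathbb F}\def\Q{\mathbb Q}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cC{\mathcal C}\def\cN{\mathcal N}\def\cO{\mathcal O}
\def\GL{\operatorname{GL}}\def\SL{\operatorname{SL}}
\def\Sym{\operatorname{Sym}}\def\Ind{\operatorname{Ind}}
\def\diag{\operatorname{diag}}\def\tr{\operatorname{tr}}
\def\sgn{\operatorname{sgn}}\def\Frob{\mathrm{Frob}}

\title[On Deligne's conjecture for products of modular forms]{On Deligne's conjecture for symmetric powers and tensor products of modular forms}
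\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's conjecture for $\Sym^a f\otimes\Sym^b g\otimes\chi$, where $a$ is odd, $f$ and $g$ are arbitrary newforms of weight at least $2$, and $\chi$ is a Dirichlet character. This includes the central values of all odd symmetric power $L$-functions of all elliptic curves over $\Q$. We also prove Blasius' conjecture, at every critical point and in every level, for each tensor product of newforms that splits into two Hodge-regular factors.
\end{abstract}

\maketitle

\section{Introduction}

A conjecture of Deligne \cite{De} expresses each critical value of a motivic $L$-function as a determinant of periods times an element of the coefficient field. Elliptic modular forms give two classical families of examples, the symmetric powers \cite[\S\,7]{De} and the tensor products \cite{Bl2}. The principal earlier results are these:
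\begin{itemize}
\item $\Sym^1$ and $\Sym^2$: Shimura \cite{Sh}, Sturm \cite{St}.
\item $\Sym^n$ for $3\le n\le6$, with conditions on the weight: Garrett--Harris \cite{GH}, Morimoto \cite{Mo}, Chen (see \cite{Ch1}).
\item $\Sym^n$ for all $n$, in weight at least $5$: Chen \cite{Ch2}.
\item Products of two forms: Shimura \cite{Sh}. Many products of three forms: Harris--Kudla \cite{HK}, Garrett--Harris \cite{GH}, Furusawa--Morimoto \cite{FM}.
\item Products of $n$ forms: Chen \cite{Ch2}, provided that the $2^n$ Hodge indices are at least $3$ apart and that, for $n\ge5$, all but two of the forms have level one.
\end{itemize}
The method of \cite{Ch2} needs non-central critical values, because these are known to be non-zero. An odd symmetric power of an elliptic curve has none. Here we give a method that works at the center as well.

\subsection{Main results}

For a newform $f$ of weight $\kappa\ge2$, let $M(f)$ be its motive, of Hodge type $\{(0,\kappa-1),(\kappa-1,0)\}$. Let $f_0,\dots,f_r$ be newforms of weights $\kappa_i\ge2$, with any levels and characters, and let $a,r\ge0$. We call
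\[
\Sym^aM(f_0)\otimes M(f_1)\otimes\cdots\otimes M(f_r)
\]
a \emph{regular product} if its Hodge numbers are at most one. This means that the integers
\[
j(\kappa_0-1)+\sum_{i\in I}(\kappa_i-1),\qquad 0\le j\le a,\quad I\subset\{1,\dots,r\},
\]
are distinct. For a motive $M$ with coefficients in a number field $E\subset\C$, write $L(s,{}^\sigma\!M)$ and $c^\pm({}^\sigma\!M)$ for the components at $\sigma|_E$ of its $L$-function (without archimedean factor) and of its Deligne periods.

\begin{conj}[Deligne]\label{C:D}
If $m\in\Z$ is critical for $M$, then
\[
\sigma\left(\frac{L(m,M)}{c^+(M(m))}\right)=\frac{L(m,{}^\sigma\!M)}{c^+({}^\sigma\!M(m))},\qquad\sigma\in{\rm Aut}(\C).
\]
\end{conj}

\begin{thm}\label{T:main}
Let $A$ and $B$ be regular products, with $A$ of even rank, and let $\chi$ be a Dirichlet character. Then $L(s,A\otimes B\otimes\chi)$ continues meromorphically to $\C$, is holomorphic at its critical points, and satisfies Conjecture \ref{C:D} at all of them.
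\end{thm}

We record two special cases.

\begin{corollary}
Conjecture \ref{C:D} holds for $\Sym^aM(f)\otimes\Sym^bM(g)\otimes\chi$ for all odd $a$, all $b\ge0$, and all newforms $f,g$ of weight at least $2$. In particular, if $E/\Q$ is an elliptic curve with real period $\Omega^+$ and purely imaginary period $\Omega^-$, then
\[
\frac{(2\pi\sqrt{-1})^{r(r+1)/2}\cdot L(r+1,\Sym^{2r+1}E)}{(\Omega^{\pm})^{(r+1)(r+2)/2}\cdot(\Omega^{\mp})^{r(r+1)/2}}\in\Q,\qquad\pm=(-1)^r.
\]
\end{corollary}

The last formula is the form that the conjecture takes by \cite[Proposition 7.7]{De}. It was tested numerically by Martin and Watkins \cite{MWa}.

\begin{corollary}
Let $f_1,\dots,f_n$ be newforms of weights $\kappa_i\ge2$. Suppose that $\{1,\dots,n\}$ can be divided into two parts so that, within each part, the numbers $\kappa_i-1$ have distinct subset sums. Then Conjecture \ref{C:D}, made explicit by Blasius \cite{Bl2}, holds for $M(f_1)\otimes\cdots\otimes M(f_n)$. For $n=3,4$ the hypothesis says only that no three weights are equal.
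\end{corollary}

\begin{rmk}
We do not treat the case where $A$ and $B$ both have odd rank, in which $A\otimes B$ has classes of type $(p,p)$. Thus we prove nothing new about a single even symmetric power.
\end{rmk}

Following Chen \cite{Ch1,Ch2}, we use cross ratios of Rankin--Selberg $L$-values to compare the given forms with CM forms. Three results make this possible in all weights.
\begin{enumerate}
\item The algebraicity theorem for $\GL_n\times\GL_{n-1}$ holds when neither representation is cuspidal (Theorem \ref{T:RS}).
\item Finitely many central values can be made non-zero at once by twisting with a representation of large rank, which has one prescribed Hodge type and all others far away (Proposition \ref{P:nv}).
\item The tensor product of such a representation with a newform is automorphic (Theorem \ref{T:tensor}).
\end{enumerate}
The first two reduce the problem to these special twists. The third lets us move one newform at a time from one side of a Rankin--Selberg product to the other.

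\subsection{Notation}

Throughout, $K=\Q(\sqrt{-1})$, and $k$ is $\Q$ or $K$. A \emph{family} is a collection $x=(x_\sigma)$ of complex numbers indexed by ${\rm Aut}(\C)$. We write $x\sim y$ if $y$ is nowhere zero and $\sigma(x_1/y_1)=x_\sigma/y_\sigma$ for all $\sigma$. In that case $x$ is either identically zero or nowhere zero.

\section{Algebraicity for pairs of isobaric representations}

\subsection{Nested representations}

We consider cuspidal representations $\Pi$ of $\GL_n(\A_k)$ such that $\Pi\otimes|\ |^{(n-1)/2}$ is regular algebraic and polarizable in the sense of \cite{BLGGT}. The parameter of $\Pi_\infty$ restricts to $\C^\times$ as $\bigoplus z^{-p}\bar z^{-q}$, with integers $p,q$ whose sum $w$ is constant. We call $w$ the \emph{weight} and the pairs $(p,q)$ the \emph{points} of $\Pi$. Such a $\Pi$ is essentially tempered everywhere, and has Galois representations $r_\Pi$ compatible with it at all finite places \cite{BLGGT,Ca}. Conjugating the Satake parameters by $\sigma$ gives a representation ${}^\sigma\Pi$ of the same kind \cite{Cl}.

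For an isobaric sum $\Pi$ of such representations, of possibly different weights, let $H(\Pi)$ be the multiset of points, and put
\[
H^*(\Pi)=\{(-p-\tfrac12,-q-\tfrac12):(p,q)\in H(\Pi)\}.
\]
Order $\R^2$ partially by setting $(p,q)\prec(p',q')$ if $p<p'$ and $q>q'$. We say that $\Pi$ is \emph{nested} if $H(\Pi)$ is a chain without repetitions. Let $\cC(k)$ be the set of nested $\Pi$ whose constituents all have the same weight.

If $k=\Q$, then $H(\Pi)$ is symmetric about the diagonal. A nested $\Pi$ of odd rank has exactly one diagonal point $(p,p)$. It comes from a summand $\sgn^e|\ |^{-p}$ of the parameter, and we call $(-1)^{e+p}$ the \emph{sign} of $\Pi$.

A pair $(\Pi,\Sigma)$ is \emph{compatible} if
\begin{equation}\label{E:crit}
(p+p'+\tfrac12)(q+q'+\tfrac12)<0\quad\text{for all }(p,q)\in H(\Pi),\ (p',q')\in H(\Sigma).
\end{equation}
Equivalently, $0$ is critical and the product has no diagonal point. For nested representations it says that $H(\Pi)\cup H^*(\Sigma)$ is a chain. The pair is \emph{balanced} if, in addition, this chain alternates between $H(\Pi)$ and $H^*(\Sigma)$ and has both ends in $H(\Pi)$. We write $L(\Pi,\Sigma)$ for the family of finite $L$-values $L(0,{}^\sigma\Pi\times{}^\sigma\Sigma)$.

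\begin{lemma}\label{L:basic}
Assume \eqref{E:crit}.
\begin{enumerate}
\item $L(s,\Pi\times\Sigma)$ is holomorphic at $0$. It is non-zero there unless the weights of a constituent of $\Pi$ and a constituent of $\Sigma$ add up to $-1$.
\item $L_v(0,\Pi\times\Sigma)$ is finite for infinitely many $v$. The same holds for $L_v(1,\Pi^\vee\times\Sigma^\vee)$.
\end{enumerate}
\end{lemma}

\begin{proof}
There is no diagonal point, so no constituent of $\Pi$ is a twist by $|\ |^s$ of a constituent of $\Sigma^\vee$. The completed $L$-function of each pair of constituents is therefore entire. Its zeros lie in the open critical strip, which contains $0$ only when the weights add up to $-1$. The archimedean factor is finite at $0$. This proves (1).

At an unramified place, a pole at $0$ requires a Frobenius eigenvalue $1$ on the weight zero part of $r_\Pi\otimes r_\Sigma$. By \eqref{E:crit} this part has no Hodge--Tate weight $0$. The Zariski closure of its image contains a Hodge--Tate cocharacter, and hence an element without the eigenvalue $1$. Now apply the Chebotarev theorem. The same argument applies to $(r_\Pi\otimes r_\Sigma)^\vee(1)$.
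\end{proof}

\subsection{Betti--Whittaker periods}

Put $b_n=\lfloor n^2/4\rfloor$ for $k=\Q$ and $b_n=n(n-1)/2$ for $k=K$. Let $K_n^\circ$ be $\R_+{\rm SO}(n)$ or $\R_+{\rm U}(n)$, respectively. Let $X_n=\GL_n(k)\backslash\GL_n(\A_k)/K_n^\circ$, taken at a neat finite level or in the limit over levels. Its Borel--Serre compactification $\overline X_n$ has a stratum $\partial_Q$ for each proper standard parabolic subgroup $Q$.

Let $\Pi$ be nested of rank $n$, and twist it by $|\ |^j$ with $j\in\frac{n-1}2+\Z$. Let $I$ be the representation induced from the twisted constituents, arranged in Langlands order. Let $V$ be the algebraic representation whose dual has the infinitesimal character of $I_\infty$. Since $\Pi$ is nested, $I_\infty$ is irreducible, and it is a generic cohomological representation. A subscript $\Pi$ will denote the generalized eigenspace attached to $I$ for the Hecke operators outside a large finite set of places.

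\begin{lemma}\label{L:coh}
\begin{enumerate}
\item Eisenstein series embed $I$ in the space of automorphic forms, and the Whittaker coefficient is injective on $I$.
\item $H^i(X_n,V)_\Pi=0$ for $i<b_n$, and
\[
H^{b_n}(X_n,V)_\Pi=H^{b_n}(\mathfrak g_n,K_n^\circ;I_\infty\otimes V)\otimes I_f.
\]
\item $H^i(\partial_Q,V)_\Pi=0$ for all $Q$ and all $i<b_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $p-q$ is injective on a chain, so no two constituents are twists of one another by a power of $|\ |$. Hence the normalizing factors of the intertwining operators are holomorphic in the closed positive chamber. The normalized operators are holomorphic there by temperedness. Thus the Eisenstein series is holomorphic. Its Whittaker coefficient is a product of Jacquet integrals, divided by partial $L$-values which are finite and non-zero. Jacquet integrals are injective on standard modules \cite{JS}. This proves (1).

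Distribute the constituents among the blocks $\GL_{m_i}$ of a Levi subgroup, with unipotent radical $N$. The infinitesimal characters of the blocks determine a Kostant representative $w$. Its length is the number of inversions between points in different blocks, summed over the embeddings of $k$. Exchanging $p$ and $q$ reverses the order of a chain, so exactly half of the pairs are inversions. Over $\Q$ at most one $m_i$ is odd. Therefore
\begin{equation}\label{E:deg}
\ell(w)+\sum_ib_{m_i}=\tfrac12\dim_\R N(k\otimes\R)+\sum_ib_{m_i}=b_n.
\end{equation}

By \cite[Theorem 18]{Fr}, automorphic forms compute $H^\bullet(X_n,V)$. By strong multiplicity one for isobaric sums, the $\Pi$-part comes from forms with the same cuspidal support as $I$. No residual representation of a Levi subgroup has this support, and no non-trivial Weyl element fixes it. Franke's filtration \cite[Theorem 14]{Fr} therefore has a single step. It identifies this space of forms with $I\otimes S(\mathfrak a)$, the space of derivatives of the Eisenstein series. By \cite[III, Theorem 3.3]{BW}, its cohomology is that of the cuspidal datum shifted by $\ell(w)$, and in the lowest degree it equals the cohomology of $I$. Cuspidal cohomology of $\GL_m$ begins in degree $b_m$, so \eqref{E:deg} gives (2).

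Finally, $H^i(\partial_Q,V)$ is induced from $\bigoplus_wH^{i-\ell(w)}(X_M,V_w)$, where $M$ is the Levi factor of $Q$ and the $V_w$ are given by Kostant's theorem. By Franke's theorem for $M$, the $\Pi$-part comes from distributions of the constituents among the blocks of $M$. The isobaric sum in each block is nested. So (3) follows from (2) for the blocks and from \eqref{E:deg}.
\end{proof}

The space $H^{b_n}(\mathfrak g_n,K_n^\circ;I_\infty\otimes V)$ is a line, except for $k=\Q$ and $n$ even, when it is the sum of two eigenlines for the component group. Fix a generator of each such line, for each archimedean representation. A vector $\varphi\in I_f$ then defines a closed form $\omega_\varphi$. Let $t_\sigma$ be the usual $\sigma$-linear isomorphism between finite Whittaker models (cf.\,\cite[\S\,2.2]{Ch1}). By Lemma \ref{L:coh}(1) and uniqueness of Whittaker functionals, ${\rm End}(I_f)=\C$. By Lemma \ref{L:coh}(2) there is thus a nowhere zero family $p(\Pi)$, depending on the twist and on the line, such that
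\begin{equation}\label{E:BW}
\sigma_*\bigl([\omega_\varphi]/p(\Pi)_1\bigr)=[\omega_{t_\sigma\varphi}]/p(\Pi)_\sigma.
\end{equation}

\subsection{Algebraicity for $\GL_n\times\GL_{n-1}$}

When the representation of $\GL_n$ is cuspidal, results of the following kind are due to Mahnkopf, Raghuram, Li--Liu--Sun and Chen \cite{Mah,Ra,LLS,Ch2}. We remove cuspidality by using cohomology relative to a part of the boundary, a device familiar from Harder's work on Eisenstein cohomology.

\begin{thm}\label{T:RS}
Fix $n\ge2$ and, if $k=\Q$, a sign $t$. There are nowhere zero families $p(\Pi)$, $p'(\Sigma)$ and $z(\Pi_\infty,\Sigma_\infty)$, each depending only on its argument, such that
\[
L(\Pi,\Sigma)\sim z(\Pi_\infty,\Sigma_\infty)\cdot p(\Pi)\cdot p'(\Sigma)
\]
for every balanced pair on $\GL_n\times\GL_{n-1}$ whose member of odd rank has sign $t$ if $k=\Q$.
\end{thm}

\begin{proof}
Use the twists $\Pi\otimes|\ |^{(n-1)/2}$ and $\Sigma\otimes|\ |^{-n/2}$, with induced representations $I,I'$ and coefficient systems $V,V'$. The alternation of the chain is exactly the branching condition for a non-zero $\GL_{n-1}$-invariant pairing $V\otimes V'\to\C$. We use the following result, proved by Sun \cite{Su} in the essentially tempered case and by Jin--Liu--Sun \cite{JLS} for all generic cohomological representations. Under the branching condition, the archimedean Rankin--Selberg integral, divided by its $L$-factor, induces a non-zero pairing between the two cohomology groups in degrees $b_n$ and $b_{n-1}$. Here the $L$-factor is finite by \eqref{E:crit}. Over $\Q$, the eigenline that contributes is determined by the action of $-1$ on the cohomology of the member of odd rank, hence by $n$ and $t$. Let $z^{-1}$ be the value of the pairing on our generators.

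\emph{Step 1: choice of vectors.}
For finite $v$, let $\lambda_v$ be the value at our point of the local zeta integral divided by its $L$-factor. It is a non-zero form on $I_v\otimes I'_v$ \cite{JPSS}. Let $P_n$ be the mirabolic subgroup. The bottom step $I_v^0$ of the Bernstein--Zelevinsky filtration of $I_v|_{P_n}$ is compactly induced from the generic character. Its coinvariants vanish for the unipotent radical of the stabilizer of any non-zero subspace of $\langle e_1,\dots,e_{n-1}\rangle$. Applying $g\mapsto{}^tg^{-1}$ gives a ${}^tP_n$-submodule $I_v^1$ with the same property for proper subspaces containing $e_n$.

The form $\lambda_v$ is non-zero on $I_v^0\otimes I'_v$ when $L_v(0,\Pi\times\Sigma)$ is finite. By the local functional equation, it is non-zero on $I_v^1\otimes I'_v$ when $L_v(1,\Pi^\vee\times\Sigma^\vee)$ is finite. By Lemma \ref{L:basic}(2), we can choose places $v_0\ne v_1$ and pure tensors $\varphi\in I_f$, $\varphi'\in I'_f$ such that
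\[
\varphi_{v_0}\in I^0_{v_0},\qquad\varphi_{v_1}\in I^1_{v_1},\qquad\lambda(\varphi,\varphi'):=\prod_v\lambda_v(\varphi_v,\varphi'_v)\ne0.
\]
Work at a neat level fixing these vectors. The maximal faces of $\overline X_n$ are indexed by pairs $(Q,g)$, where $Q$ is a maximal standard parabolic and $g\in\GL_n(\A_{k,f})$ is taken modulo $Q(k)$ and the level. Let $\mathcal B$ be the union of the closed faces for which $g_v\varphi_v$ has zero image in the Jacquet module along $Q$, for $v=v_0$ or $v=v_1$. This set is stable under the Hecke correspondences at other places. It does not change when $\varphi$ is replaced by $t_\sigma\varphi$.

\emph{Step 2: the global integral.}
Let $Y$ be the locally symmetric space of $\GL_{n-1}$, formed without dividing by $\R_+$. It has dimension $b_n+b_{n-1}$, a proper map $\iota:Y\to X_n$, and a projection ${\rm pr}:Y\to X_{n-1}$.

Let $h$ lie in a Siegel set of $\GL_{n-1}(\A_k)$, with no restriction on its determinant. Let $w$ be the permutation that moves the last entry of $\diag(h,1)$ to its place, by size, among the diagonal coordinates of $h$. Then $w\diag(h,1)$ lies in a fixed Siegel set of $\GL_n(\A_k)$. Each subspace in the flag obtained by applying $w^{-1}$ to the standard flag either lies in $\langle e_1,\dots,e_{n-1}\rangle$ or contains $e_n$. Both $I^0_{v_0}$ and $I^1_{v_1}$ are stable under $\GL_{n-1}$. Consequently every maximal face that meets the closure of $\iota(Y)$ belongs to $\mathcal B$.

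An automorphic form in $I$ with finite part $\varphi$ has zero constant term along each face in $\mathcal B$. It therefore decays rapidly towards that face, as do its derivatives \cite[I.2.10]{MW}. In particular $\iota^*\omega_\varphi$ is rapidly decreasing on $Y$. Such a form is also cuspidal on $P_n(\A_k)$, so it has the usual Whittaker expansion there. Insert $|\det|^s$, unfold for large ${\rm Re}(s)$, and continue to $s=0$. Up to a rational volume factor, we obtain
\begin{equation}\label{E:int}
\int_Y\iota^*\omega_\varphi\wedge{\rm pr}^*\omega_{\varphi'}=z^{-1}\cdot\lambda(\varphi,\varphi')\cdot L(0,\Pi\times\Sigma).
\end{equation}

\emph{Step 3: a relative class.}
In local coordinates at a corner of $\overline X_n$, let $r$ be the product of the defining functions of the faces, and $r_{\mathcal B}$ the product over the faces in $\mathcal B$. Consider the $V$-valued forms for which each derivative is $O(r_{\mathcal B}^Nr^{-C})$ for some $C$ and all $N$. They form a complex of fine sheaves. Away from $\mathcal B$ it resolves $V$, by the Poincar\'e lemma with moderate growth \cite{Bo}. At a point of $\mathcal B$ it is acyclic, because integration from $0$ in the defining function of one face in $\mathcal B$ is a contracting homotopy. So the complex computes $H^\bullet(\overline X_n,\mathcal B;V)$, and so does the subcomplex of forms vanishing near $\mathcal B$.

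The form $\omega_\varphi$ lies in this complex and defines a Hecke eigenclass $c_\varphi\in H^{b_n}(\overline X_n,\mathcal B;V)_\Pi$. Write $\omega_\varphi=\omega_0+d\eta$ in the complex, with $\omega_0$ vanishing near $\mathcal B$. By Step 2, $\iota^*\omega_0$ has compact support and $\iota^*\eta$ is rapidly decreasing. By Stokes' theorem, \eqref{E:int} is the Poincar\'e pairing of $\iota^*c_\varphi\in H_c^{b_n}(Y,V)$ with ${\rm pr}^*[\omega_{\varphi'}]$.

\emph{Step 4: rationality.}
Cover $\mathcal B$ by its intersections with the closures of the $\partial_Q$, for $Q$ maximal. Every intersection of members of this cover is a Hecke-stable union of components of the closure of a stratum. The Mayer--Vietoris spectral sequence and Lemma \ref{L:coh}(3) give $H^{b_n-1}(\mathcal B,V)_\Pi=0$. Hence
\[
H^{b_n}(\overline X_n,\mathcal B;V)_\Pi\longrightarrow H^{b_n}(X_n,V)_\Pi
\]
is injective, and likewise for each ${}^\sigma\Pi$. So \eqref{E:BW} also holds for the classes $c_\varphi$. The Poincar\'e pairing commutes with $\sigma$. Finally, $\lambda(t_\sigma\varphi,t_\sigma\varphi')$ and $\sigma(\lambda(\varphi,\varphi'))$ differ by a non-zero factor depending only on $\sigma$ and the central character of $\Sigma$ \cite[\S\,3.3]{Ra}. Absorb this factor into the period of $\Sigma$ to define $p'(\Sigma)$. The theorem now follows from \eqref{E:int}.
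\end{proof}

\section{Non-vanishing of central values}

We call $T\in\cC(k)$ \emph{$R$-sparse} if the first coordinates of its points are at least $R$ apart. An \emph{$R$-test} over $K$ is an $R$-sparse element of $\cC(K)$. An $R$-test over $\Q$ is an element of $\cC(\Q)$ which is either $R$-sparse of odd rank, or automorphically induced from an $R$-test over $K$.

\begin{prop}\label{P:nv}
Let $\cN$ be a finite set of essentially tempered cuspidal representations of general linear groups over $k$. Let $x\in\Z^2$ and $R>0$. There is an $R$-test $T$ over $k$ with the following properties.
\begin{enumerate}
\item $x\in H(T)$. If $k=\Q$ and $x$ is diagonal, then $T$ has any prescribed sign.
\item The points of $T$ other than $x$, and other than its mirror image if $k=\Q$, satisfy $|p-q|>R$ and are at least $R$ apart.
\item $L(s,N\times T)$ is non-zero at its center for all $N\in\cN$.
\end{enumerate}
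\end{prop}

We call the points in (2) \emph{remote}. The proof is a Poincar\'e series argument in the spirit of the Burger--Sarnak principle. Harris \cite{Ha} uses that principle for a similar purpose on definite unitary groups.

\begin{proof}
If $k=\Q$ and $x$ is not diagonal, we induce from $K$, taking $p-q$ large and positive at the remote points. There remain the case $k=K$, and the case $k=\Q$ with $x$ diagonal. Let $N_1,\dots,N_s$ be the distinct unitary normalizations of the members of $\cN$, and let $m$ be the sum of their ranks. We may assume $m>0$. Let $G$ be ${\rm U}(m,m)$ in the first case and ${\rm Sp}_{2m}$ in the second.

We shall take $T=T_0\otimes\phi$, where $T_0$ is the transfer of a generic cuspidal representation of $G(\A)$ in the discrete series at infinity, and $\phi$ is a Hecke character of $k$. In the unitary case we fix one entry of the Harish-Chandra parameter to be $\frac12$. We choose $\phi_\infty$ so that this entry, or in the symplectic case the one-dimensional summand, gives the point $x$ with the required sign. All other entries will be large and far apart. Then (1) and (2) hold.

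Let $\tau$ be the isobaric sum of the twists of the $N_i$ by the unitary part of $\phi$. Let $\omega$ be the Weil representation on $\mathcal S(\A_k^m)$. Let $J(s)$ be induced from $\tau|\ |^s$ on the Siegel parabolic $P$, twisted by the inverse of the character that enters the definition of $\omega$. In the symplectic case $\omega$ and $J(s)$ are genuine representations of the metaplectic group. We take $\phi$ so ramified that no non-trivial Weyl element fixes the cuspidal datum of $J(0)$. The Eisenstein series $E(g,F,s)$ is holomorphic at $s=0$, which is on the unitary axis. Its constant term shows that $F\mapsto E(\cdot,F,0)$ is injective.

We recall the integral of Gelbart--Piatetski-Shapiro and Ginzburg--Rallis--Soudry \cite{GPS}, \cite[Chapter 3]{GRS}. Let $\pi$ be cuspidal on $G(\A)$ and $\varphi\in\pi$. The following integral vanishes unless $\pi$ is globally generic, and in that case, for factorizable data,
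\begin{equation}\label{E:GPS}
\int_{G(\Q)\backslash G(\A)}\varphi(g)\theta(g,\Phi)E(g,F,s)\,dg=\frac{L^S(s+\frac12,\pi\times\tau)}{D^S(2s+1)}\prod_{v\in S}Z_v(s).
\end{equation}
Here $D$ is the Asai or symmetric square $L$-function of the inducing representation. It does not vanish at $1$, by a theorem of Shahidi.

A generic $\pi$ has a transfer $T_0$, which is an isobaric sum of conjugate self-dual, respectively self-dual, cuspidal representations \cite{CKPSS,KK,GRS}. If $\pi_\infty$ is in the discrete series, then $T_0$ is regular, so $T_0$ and $\pi$ are tempered everywhere. The standard estimates for tempered Whittaker functions then show that the $Z_v(s)$ converge for ${\rm Re}(s)>-\frac12$. It thus suffices to find $\pi$, with the desired $\pi_\infty$, for which \eqref{E:GPS} is non-zero at $s=0$.

Let $v$ be a place, and $U$ the unipotent radical of $P$. As a unitary representation, $\omega_v|_P$ is induced from a character of $P_mU$, where $P_m\subset\GL_m$ is the mirabolic subgroup. Also $\tau_v|_{P_m}$ is unitarily induced from the generic character, by the theory of the Kirillov model. Induction in stages gives an isomorphism of Hilbert spaces
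\[
\omega_v\,\widehat\otimes\,J_v(0)\simeq L^2(N_0\backslash G_v,\psi),
\]
where $N_0$ is a maximal unipotent subgroup and $\psi$ is generic. This space contains every $\psi$-generic supercuspidal representation when the center is compact. At infinity it contains every $\psi$-generic discrete series \cite[Chapter 15]{Wa}.

Let $S_0$ consist of $\infty$ and a prime inert in $K$. Choose a $\psi$-generic supercuspidal representation at that prime, and a $\psi$-generic discrete series with the dual of the desired parameter. There are a matrix coefficient $h$ on $G_{S_0}$ of the dual of their product, and a vector $\xi_0\in\omega_{S_0}\otimes J_{S_0}(0)$, such that $h\xi_0\ne0$. We take both to be finite under maximal compact subgroups.

For $\xi=\Phi\otimes F$ put $\Theta_\xi(g_1,g_2)=\theta(g_1,\Phi)E(g_2,F,0)$. These functions have moderate growth, with an exponent independent of $\xi$. The rate of decay of $h_\infty$ tends to infinity with the distance of its parameter from the walls \cite{TV}. So, if the entries of the parameter are far enough apart, the integral
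\[
\Psi(g_1,g_2)=\int_{G_{S_0}}h(y)\,\Theta_{\xi_0\otimes\xi^0}(g_1y,g_2y)\,dy
\]
converges, with moderate growth, for every vector $\xi^0$ away from $S_0$.

We claim that $\Psi\ne0$ for some $\xi^0$. Choose a projector $e$ onto finitely many compact types in each variable such that $eh\xi_0\ne0$. By admissibility, $e\Psi=\Theta_{eh\xi_0\otimes\xi^0}$. As $E$ is injective, it is enough to see that each $\Phi_0\ne0$ at $S_0$ has a complement $\Phi^0$ with $\theta(1,\Phi_0\otimes\Phi^0)\ne0$. For this, take the characteristic function of a sufficiently small neighborhood of a rational point where $\Phi_0\ne0$. This proves the claim.

By weak approximation, $\Psi$ is non-zero at a pair $(g_1,g_2)$ with trivial components at $S_0$. After translating $\xi^0$, we may assume that $\Psi(1,1)\ne0$. Thus the convolution of $\theta E$ with $h$, which is $g\mapsto\Psi(g,g)$, is a non-zero automorphic form. It is cuspidal because $h$ is supercuspidal at one place, and it generates the chosen discrete series at infinity. Pairing it with its complex conjugate, we find a cuspidal $\pi$ for which \eqref{E:GPS} is non-zero at $s=0$.
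\end{proof}

\section{Proof of main results}

\subsection{Periods and known algebraicity results}

Let $\underline f=(f_i)$ be a tuple of newforms of weights $\kappa_i$. Let $\underline\theta=(\theta_i)$ be newforms of the same weights with CM by $K$. For $M(\theta_i)$ we take the restriction of scalars of the motive of the corresponding Hecke character \cite{Sc}. Define the families
\[
u_i^\pm=\frac{c^\pm(M(f_i))}{c^\pm(M(\theta_i))},\qquad d_i=\frac{\delta(M(f_i))}{\delta(M(\theta_i))},
\]
where $\delta$ is the determinant of the comparison isomorphism.

Let $V$ be a polynomial representation of $\prod_i\GL_2$, of degree $a_i$ in the $i$-th factor. It defines motives $V(\underline f)$ and $V(\underline\theta)$, with a common archimedean parameter $V_\infty$. We use the same symbols for the associated automorphic representations over $k$, when they exist. Let $c$ be the group element with all components $\diag(1,-1)$. Let $H_i$ be $\diag(1,-1)$ in the $i$-th Lie algebra, and let $\lambda=(\lambda_i)$ run through the joint eigenvalues of the $H_i$ on $V$, with multiplicity.

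Let $\rho$ be a representation of the Weil group of $\R$ that satisfies \eqref{E:crit} with $V_\infty$. Let $t(\rho)$ be the sum of the signs of its one-dimensional summands. For a motive this is the trace of $F_\infty$. Put
\[
P_V(\rho)=\prod_i(u_i^+)^{\alpha_i}(u_i^-)^{\beta_i}d_i^{\gamma_i},
\]
where
\begin{align*}
\alpha_i+\beta_i+2\gamma_i&=\tfrac12a_i\dim V\dim\rho,\\
\alpha_i+\beta_i&=\tfrac12\sum_{\lambda}\sum_{(p,q)\in H(\rho)}\lambda_i\sgn\Bigl(q-p+\sum_j\lambda_j(\kappa_j-1)\Bigr),\\
\alpha_i-\beta_i&=\tfrac12\tr(H_ic\,|\,V)\,t(\rho).
\end{align*}
For $T$ over $\Q$, we write $P_V(T)$ for $P_V(T_\infty)$. For $T$ over $K$, we first induce $T_\infty$ to $\R$. The function $P$ is multiplicative for direct sums in $V$ and in $\rho$. Since $H_i$ acts on a tensor product as a derivation,
\begin{equation}\label{E:Leib}
P_{U\otimes W}(\rho)=P_U(W_\infty\otimes\rho)\cdot P_W(U_\infty\otimes\rho).
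\end{equation}

\begin{lemma}\label{L:per}
The exponents are integers. If $N$ is a motive over $\Q$ with parameter $\rho$, then
\[
c^+(V(\underline f)\otimes N)\sim P_V(\rho)\cdot c^+(V(\underline\theta)\otimes N).
\]
\end{lemma}

\begin{proof}
We argue as in \cite[Proposition 7.7]{De} and \cite{Yo}. Take Betti bases of eigenvectors for $F_\infty$, and de Rham bases adapted to the Hodge filtrations. The period matrix $X_i$ of $M(f_i)$ then has first row $(c^+,c^-)$ and determinant $\delta$. The left side is a polynomial in the $X_i$, with coefficients depending only on $V$, $N$ and the $\kappa_i$.

This polynomial transforms by characters when $X_i$ is multiplied on the left by the Borel subgroup fixing the Hodge line, and on the right by the diagonal torus. These groups have an open orbit on $\GL_2$. So the polynomial is a constant times a monomial in the $c^+$, $c^-$ and $\delta$. The three equations above record its degree, the trace of $H_i$ on the quotient by the Hodge filtration, and the trace of $H_i$ on the $+1$-eigenspace of $F_\infty$. Every irreducible $\rho$ comes from a motive, so integrality follows as well.
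\end{proof}

We use the following known results.

\begin{thm}\label{T:known}
Let $f$ be a newform of weight at least $2$.
\begin{enumerate}
\item {\rm (Blasius \cite{Bl1}; see also \cite{Sc})} Conjecture \ref{C:D} holds for the motives of algebraic Hecke characters of $K$.
\item {\rm (Shimura \cite{Sh}, with \cite[\S\,7]{De} and (1))} It holds for $M(f)\otimes N$, where $N$ is the motive of a Dirichlet character, or the restriction of scalars of the motive of an algebraic Hecke character of $K$.
\item {\rm (Rohrlich \cite{Ro})} Fix a prime $p$ not dividing the level. The central value of $L(s,f\otimes\chi)$ is non-zero for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.
\end{enumerate}
\end{thm}

\subsection{Reduction to tests}

In the rest of this section, a \emph{Hecke summand} is an algebraic Hecke character of $K$ if $k=K$, and the automorphic induction of one with a non-diagonal point if $k=\Q$. Hecke summands exist with any such point, and they are $R$-tests for every $R$.

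A \emph{comparison} over $k$ is a triple $(A,A',P)$ of the following kind. The representations $A,A'\in\cC(k)$ satisfy $A_\infty=A'_\infty$. The function $P$ assigns a nowhere zero family to each archimedean parameter compatible with $A$. It is multiplicative for direct sums, and it takes a single value on all Hecke summands $D$ with $H^*(D)$ beyond the ends of $H(A)$. Examples are $(A,A,1)$, and $(V(\underline f),V(\underline\theta),P_V)$ when the first two entries lie in $\cC(k)$.

A comparison is \emph{valid} if there is a finite set $\cN_A$ of essentially tempered isobaric representations, all of whose points belong to $H(A)$, with the following property. For each $w$ there is an $R$ such that
\begin{equation}\label{E:valid}
L(A,T)\sim P(T)\cdot L(A',T)
\end{equation}
for every $R$-test $T$ of weight $w$, compatible with $A$, for which $L(A',T)$ is nowhere zero and $L(0,N\times T)\ne0$ for all $N\in\cN_A$. We may always include $A$ and $A'$ in $\cN_A$. Clearly $(A,A,1)$ is valid.

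\begin{prop}\label{P:key}
Let $(A,A',P)$ and $(B,B',Q)$ be valid comparisons, with $A$ and $B$ compatible. If $L(0,A'\times B')\ne0$, then
\[
L(A,B)\sim P(B)\cdot Q(A)\cdot L(A',B').
\]
In particular, \eqref{E:valid} holds for every compatible $T\in\cC(k)$ with $L(0,A'\times T)\ne0$.
\end{prop}

\begin{proof}
Between two comparable integral points there is a point with half-integral coordinates, and conversely. So we can enlarge $H(A)\cup H^*(B)$ to a chain in which the two kinds of points alternate. Call the added points \emph{new}. If $k=\Q$, we do this symmetrically, and below we count a point and its mirror image only once. The chain then has a diagonal point. We give it the sign of $A$ or $B$ if it is not new, and an arbitrary sign otherwise.

Using Proposition \ref{P:nv} and Lemma \ref{L:basic}(1), choose tests in the following order, with the prescribed sign at the diagonal point.
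\begin{enumerate}
\item For each new integral point $x$, choose $S_x$ with $x\in H(S_x)$ and $L(0,N\times S_x)\ne0$ for all $N\in\cN_B$.
\item For each half-integral point $y$, choose $T_y$ with $y\in H^*(T_y)$ and $L(0,N\times T_y)\ne0$ for all $N$ in $\cN_A$ or chosen in (1).
\item For each $x\in H(A)$, choose $S_x$ with $x\in H(S_x)$ and $L(0,N\times S_x)\ne0$ for all $N$ in $\cN_B$ or chosen in (2).
\end{enumerate}
The weights of these tests are determined by the chain. We fix beforehand an integer $w_0$ whose sum with each of these weights is different from $-1$. At each choice we take $R$ large enough for \eqref{E:valid} in both comparisons. We also take it so large that the remote points lie far beyond all points used before, with all gaps large compared with $w_0$ and the other weights.

All these points form a chain, and it can fail to alternate only at large gaps. Insert Hecke summands of weight $w_0$ near the middles of those gaps, and far beyond the ends if necessary. We obtain a balanced pair
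\[
\widetilde\Pi=\bigl(\boxplus_xS_x\bigr)\boxplus C,\qquad\widetilde\Sigma=\bigl(\boxplus_yT_y\bigr)\boxplus D.
\]
Put $S^{\rm old}=\boxplus_{x\in H(A)}S_x$ and $T^{\rm old}=\boxplus_{y\in H^*(B)}T_y$. Let $C_1$ be a sum of Hecke summands of weight $w_0$, one near each remote point of $S^{\rm old}$. Define $D_1$ in the same way from $T^{\rm old}$.

Let $\Pi$ and $\Pi'$ be obtained from $\widetilde\Pi$ by replacing $S^{\rm old}$ with $A\boxplus C_1$ and $A'\boxplus C_1$, respectively. Let $\Sigma$ and $\Sigma'$ be obtained from $\widetilde\Sigma$ by replacing $T^{\rm old}$ with $B\boxplus D_1$ and $B'\boxplus D_1$. Each of $\Pi,\Pi',\widetilde\Pi$ is balanced with each of $\Sigma,\Sigma',\widetilde\Sigma$, and the sign is the same for all these pairs. Theorem \ref{T:RS} gives
\begin{equation}\label{E:cross}
\frac{L(\Pi,\Sigma)}{L(\Pi',\Sigma')}\sim\frac{L(\Pi,\widetilde\Sigma)}{L(\Pi',\widetilde\Sigma)}\cdot\frac{L(\widetilde\Pi,\Sigma)}{L(\widetilde\Pi,\Sigma')}.
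\end{equation}
Indeed, every term other than $L(\Pi,\Sigma)$ is non-zero at $\sigma=1$. This follows from the hypothesis, from (1)--(3), and from the choice of $w_0$. By Theorem \ref{T:RS} these terms are nowhere zero, and hence so are all their factors. Cancelling the common factors in \eqref{E:cross} leaves
\[
\frac{L(A,B)}{L(A',B')}\sim\frac{L(A,T^{\rm old})\,L(A',D_1)}{L(A',T^{\rm old})\,L(A,D_1)}\cdot\frac{L(B,S^{\rm old})\,L(B',C_1)}{L(B',S^{\rm old})\,L(B,C_1)}.
\]
By validity, the first quotient on the right is $\sim P(T^{\rm old})/P(D_1)$. The remote points of $T^{\rm old}$ cancel against $D_1$, so this equals $P(B)$. In the same way the second quotient is $\sim Q(A)$. For the last assertion, use the comparison $(T,T,1)$.
\end{proof}

\subsection{Rank at most two}

\begin{lemma}\label{L:base}
Let $V$ be the standard representation or the determinant of one factor $\GL_2$. Then $(V(\underline f),V(\underline\theta),P_V)$ is valid over $K$ and over $\Q$.
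\end{lemma}

\begin{proof}
Write $A=V(\underline f)$ and $A'=V(\underline\theta)$, and take $\cN_A=\{A,A'\}$. For a test induced from $K$, the relation \eqref{E:valid} over $\Q$ is the same as the relation over $K$. So we may assume that $T$ is sparse, and of odd rank if $k=\Q$. In the latter case compatibility forces $A$ to have rank two.

If $A$ has rank two, Theorem \ref{T:known}(3) provides a character $D$ of $k$, coming from a Dirichlet character times a power of the norm, such that $H^*(D)$ lies between the two points of $A$ and
\[
L(0,A\times D)\,L(0,A'\times D)\ne0.
\]
If $k=\Q$, we take $D_\infty$ to be the one-dimensional summand of $T_\infty$. For large $R$, at most one point of $H^*(T)$ lies between the points of $A$. Put $\Sigma=T\boxplus D$ if there is none, and $\Sigma=T$ otherwise. If $A$ has rank one, put $\Sigma=T$ and omit $D$.

Choose $w_0$ whose sum with each of the weights of $A$, $T$ and $D$ is different from $-1$. Add Hecke summands of weight $w_0$ near the middles of the gaps of $H^*(\Sigma)$ that contain no point of $A$, and far beyond the ends if necessary. For large $R$ this gives $\Pi=A\boxplus C$ and $\Pi'=A'\boxplus C$, both balanced with $\Sigma$. All gaps of $\Pi$ are large, except the one between the two points of $A$. So there is also a representation $\widetilde\Sigma$, balanced with $\Pi$, which is a sum of $D$ and Hecke summands of weight $w_0$. We obtain
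\[
\frac{L(A,\Sigma)}{L(A',\Sigma)}\sim\frac{p(\Pi)}{p(\Pi')}\sim\frac{L(A,\widetilde\Sigma)}{L(A',\widetilde\Sigma)}\sim P_V(\widetilde\Sigma)=P_V(\Sigma).
\]
The first two relations come from Theorem \ref{T:RS}. The third comes from Theorem \ref{T:known}(1),(2) and Lemma \ref{L:per}. If $\Sigma=T\boxplus D$, the same two results allow us to cancel the factor belonging to $D$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

Let $V=\Sym^a\boxtimes\,{\rm std}\boxtimes\cdots\boxtimes{\rm std}$ define a regular product. Then $V(\underline f)$ is automorphic and lies in $\cC(k)$. For $\Sym^af_0$ this is the theorem of Newton--Thorne \cite{NT2}, and each further factor is added by Theorem \ref{T:tensor}. For $V(\underline\theta)$ it follows from automorphic induction.

\begin{prop}\label{P:ind}
The comparison $(V(\underline f),V(\underline\theta),P_V)$ is valid over $K$ and over $\Q$.
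\end{prop}

\begin{proof}
We treat $K$ first and then $\Q$. As in Lemma \ref{L:base}, we then need to consider only sparse tests $T$.

Suppose that the comparison for $U$ is valid, and let $W$ be the standard representation or the determinant of one factor. Let $T$ be sufficiently sparse and compatible with $(U\otimes W)_\infty$. Then $W(\underline f)\boxtimes T$ exists in $\cC(k)$ by Theorem \ref{T:tensor}, and $U(\underline\theta)\boxtimes T$ exists in $\cC(k)$ by automorphic induction. The representations $U(\underline\theta)\boxtimes W(\underline f)$ and $U(\underline\theta)\boxtimes W(\underline\theta)$ are also automorphic, by automorphic induction. Assume that their Rankin--Selberg $L$-functions with $T$ do not vanish at $0$. Two applications of the last assertion of Proposition \ref{P:key} give
\begin{align*}
L(U(\underline f),W(\underline f)\boxtimes T)&\sim P_U(W_\infty\otimes T_\infty)\cdot L(U(\underline\theta),W(\underline f)\boxtimes T),\\
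L(W(\underline f),U(\underline\theta)\boxtimes T)&\sim P_W(U_\infty\otimes T_\infty)\cdot L(W(\underline\theta),U(\underline\theta)\boxtimes T).
\end{align*}
The last $L$-value in the first line equals the first $L$-value in the second line. By \eqref{E:Leib},
\begin{equation}\label{E:step}
L((U\otimes W)(\underline f),T)\sim P_{U\otimes W}(T)\cdot L((U\otimes W)(\underline\theta),T).
\end{equation}

We now treat $\Sym^a$ by induction on $a$. The case $a=0$ is trivial and the case $a=1$ is Lemma \ref{L:base}. For $a\ge2$ we have
\[
\Sym^{a-1}\otimes\,{\rm std}=\Sym^a\oplus(\Sym^{a-2}\otimes\det).
\]
Every point of the left side is a point of $\Sym^a$. So a test compatible with $\Sym^a$ is compatible with the other two terms, and \eqref{E:step} applies to each of those two. Let $\cN_A$ contain the representations needed for these two applications, together with $(\Sym^{a-2}\otimes\det)(\underline f)$. Dividing one relation by the other proves validity for $\Sym^a$. The remaining factors of $V$ are added one at a time by \eqref{E:step}.
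\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Write $A=V(\underline f)$ and $B=W(\underline g)$, and put $M=A\otimes B\otimes\chi$. By local-global compatibility, $L(s,M)$ is a Rankin--Selberg $L$-function, so it has a meromorphic continuation. Let $m$ be critical. Since $A$ has even rank, $F_\infty$ has trace zero on $M$. Criticality requires it to act as a scalar on the part of type $(p,p)$, so this part is zero. Thus $A$ and $B\otimes\chi|\ |^m$ are compatible, and holomorphy at $m$ follows from Lemma \ref{L:basic}.

Choose CM forms $\underline\theta$ and $\underline\theta'$ with the same weights as $\underline f$ and $\underline g$. The motive
\[
M'=V(\underline\theta)\otimes W(\underline\theta')\otimes\chi
\]
is a direct sum of restrictions of scalars of motives of Hecke characters of $K$, all with non-diagonal points. Twisting one $\theta_i$ with $a_i>0$ by a Dirichlet character $\eta$ twists $M'$ by $\eta^{a_i}$. By Theorem \ref{T:known}(3), we can therefore arrange that $L(m,M')\ne0$.

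Validity is preserved when both representations in a comparison are twisted by $\chi|\ |^m$, since the twist can be moved to the test. Propositions \ref{P:key} and \ref{P:ind}, and two applications of Lemma \ref{L:per}, now give
\[
\frac{L(m,M)}{L(m,M')}\sim P_V(W_\infty\otimes\chi_\infty|\ |^m)\cdot P_W(V_\infty\otimes\chi_\infty|\ |^m)\sim\frac{c^+(M(m))}{c^+(M'(m))}.
\]
By Theorem \ref{T:known}(1), $L(m,M')\sim c^+(M'(m))$. Hence $L(m,M)\sim c^+(M(m))$.
\end{proof}

\appendix

\section{Automorphy of tensor products with a newform}

\begin{thm}\label{T:tensor}
Let $f$ be a newform of weight at least $2$, and let $T\in\cC(k)$. If $r_f\otimes r_T$ has distinct Hodge--Tate weights, then it is attached to a representation $f\boxtimes T\in\cC(k)$.
\end{thm}

For $f$ of level one, a result of this kind is due to Arias-de-Reyna and Dieulefait \cite{AD}. Dieulefait and Pacetti \cite{DP} proposed deducing functoriality from an analogue of Mazur's connectedness theorem for Hecke algebras, in spaces of forms with the good-dihedral types of Khare--Wintenberger \cite{KW}. We prove such an analogue in Proposition \ref{P:conn}. To pass along a congruence we use Proposition \ref{P:FLT}. It is a variant of the functoriality lifting theorems of Newton--Thorne \cite[\S\,2]{NT2}, \cite[\S\,4]{NT3}, and its proof follows theirs.

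\subsection{Preliminaries}

Let $F$ be totally real and $L=FK$. Below, $T$ is a polarizable regular algebraic cuspidal representation of $\GL_m(\A_L)$, up to our normalizing twist. We use the following results of \cite{BLGGT} on polarized regular $\ell$-adic representations of $G_L$ of rank $n$. In (L1) and (L2), $\ell>2(n+1)$, $\zeta_\ell\notin L$, and the residual representation is irreducible on $G_{L(\zeta_\ell)}$.
\begin{itemize}
\item[(L1)] Of two congruent representations that are potentially diagonalizable above $\ell$, one is automorphic if the other is (Theorem 4.2.1).
\item[(L2)] Suppose that $r_T$ is potentially diagonalizable above $\ell$. Take a finite set of places split in $L/F$ that contains the ramified and the $\ell$-adic places. At these places choose local lifts of $\bar r_T$, regular and potentially diagonalizable above $\ell$. Then $\bar r_T$ has an automorphic lift on the same local components (Theorem 4.4.1).
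\item[(L3)] In a regular compatible system, for a set of $\ell$ of density one, irreducible members are residually irreducible on $G_{L(\zeta_\ell)}$ (Proposition 5.3.2).
\end{itemize}
Fontaine--Laffaille representations and two-dimensional potentially Barsotti--Tate representations are potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT}, \cite[Lemma 4.4.1]{GK}. This property is stable under tensor products. Automorphy may be checked after any tower of cyclic totally real extensions over which the representation stays irreducible \cite[Lemma 2.2.2]{BLGGT}. A \emph{base change} will always mean such a tower.

\begin{lemma}\label{L:irr}
Let $\pi$ be a non-CM form of parallel weight $\kappa\ge2$, with $r_\pi\otimes r_T$ regular. If $r_T$ is irreducible on an open subgroup of $G_L$, then so is $r_\pi\otimes r_T$.
\end{lemma}

\begin{proof}
The Lie algebra of the Zariski closure of the joint image has a simple factor mapping onto $\mathfrak{sl}_2\subset{\rm End}(r_\pi)$. If this factor acted non-trivially on $r_T$, a root vector would connect two Hodge--Tate weights of $r_T$ differing by $\kappa-1$. That contradicts regularity. So the closure contains $\SL_2\times1$, and the lemma follows.
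\end{proof}

Call $T$ \emph{large} if its Hodge--Tate weights are at least $2$ apart and it is a twist of the Steinberg representation at some finite place. Then $r_T$ is irreducible on every open subgroup. The same holds for $r_\pi\otimes r_T$ whenever $\pi$ is non-CM of parallel weight two.

\subsection{Safe congruences}

Let $\pi,\pi'$ be Hilbert newforms over $F$ of parallel weight two and trivial central character. A congruence $\bar r_\pi\simeq\bar r_{\pi'}$ in characteristic $p$ is \emph{safe} if the following conditions hold.
\begin{itemize}
\item The projective image contains ${\rm PSL}_2(\F_{p^a})$ with $p^a>2m+3$.
\item The two forms are twists of Steinberg at the same places.
\item They are potentially ordinary at the same places above $p$.
\end{itemize}

\begin{prop}\label{P:FLT}
Let $T$ be large, and let $\pi,\pi'$ be safely congruent. If $r_{\pi'}\otimes r_T$ is automorphic, then so is $r_\pi\otimes r_T$.
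\end{prop}

\begin{proof}
\emph{Step 1: reductions.}
After a base change, $T$ ramifies only at places split in $L/F$. By (L3), choose a prime $\ell\equiv1\pmod4$, different from $p$ and larger than $(2m+1)^m$, at which (L1) applies to both tensor products. Choose a split place $u\nmid p\ell$ where $\pi$, $\pi'$ and $T$ are unramified, and whose Frobenius acts trivially on $\zeta_\ell$ and on the reduction of $r_T$ modulo $\ell$. By (L2) and (L1), we may replace $T$ by another large representation whose inertial image at $u$ is generated by
\begin{equation}\label{E:inertia}
\diag\bigl(\zeta_\ell^{(2m+1)^j}\bigr)_{0\le j<m}.
\end{equation}
From now on, Galois representations have coefficients in a large $p$-adic ring of integers $\cO$. Twist $T$ so that $\rho=r_\pi\otimes r_T$ and $\rho'=r_{\pi'}\otimes r_T$ are conjugate self-dual, with multiplier the $(1-2m)$-th power of the cyclotomic character.

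After a base change split at $u$, we may assume the following.
\begin{itemize}
\item $L/F$ is unramified at all finite places, and $4\mid[F:\Q]$.
\item $\pi$ and $\pi'$ are Steinberg at an even number of places and unramified elsewhere. Let $S$ consist of these places and those above $p$.
\item $\bar r=\bar r_\pi$ is trivial on the decomposition groups at $S$, and $T$ is Iwahori-spherical above $p$.
\item The places in $S$, and those where $T$ ramifies, split in $L$.
\end{itemize}

\emph{Step 2: patching in rank two.}
At $v\in S$, take the fixed-determinant lifting ring of the kind shared by $\pi_v$ and $\pi'_v$: Steinberg, ordinary crystalline, or non-ordinary crystalline. At the real places take the ring of odd lifts. These rings are $\cO$-flat domains, of relative dimension $3+[F_v:\Q_p]$ above $p$, $3$ at the other finite places, and $2$ at infinity \cite{Ki1,Ki2,Ge1,KW}. For the Steinberg ring above $p$ one argues as away from $p$: the lifts, with their invariant line, are parametrized by a vector bundle of cocycles of rank $2+[F_v:\Q_p]$ over $\mathbb P^1$.

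We quote the output of the Taylor--Wiles--Kisin method for these local rings \cite[\S\,3]{Ki1}, \cite{Ki2}, \cite[Part II, \S\S\,5, 9]{KW}. The places are chosen as in \cite[\S\,2]{NT2}, with $n=m+1$ there. There are an integer $h$ and an elementary abelian $2$-group $\mathcal X$, trivial for odd $p$. For each $N$ there is a set $Q_N$ of $h$ places outside $S$, split in $L$ and of norm $1$ modulo $p^N$. They have the following properties.
\begin{enumerate}
\item[(a)] For $v\in Q_N$, the ratio of the eigenvalues $\alpha_v,\beta_v$ of $\bar r(\Frob_v)$ has order greater than $m$.
\item[(b)] Let $\Delta_N\simeq(\Z/p^N)^h$ be the quotient of $\prod_{v\in Q_N}k(v)^\times$. Let $\T_N$ be the localized Hecke algebra of the definite quaternion algebra at the corresponding level. It is an $\cO[\Delta_N]$-algebra. The group $\mathcal X$ acts on it by twisting with quadratic characters unramified outside $Q_N$.
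\item[(c)] Let $\T_\infty$ be the patched limit of the $\T_N$. Then $\mathcal X$ permutes the irreducible components of ${\rm Spec}\,\T_\infty[1/p]$ transitively.
\end{enumerate}
The conditions imposed on $Q_N$ are splitting conditions, condition (a), and conditions on the restrictions of classes in $H^1(G_{F,S},\cdot)$. They involve only the Frobenius classes in a finite quotient of $G_{F,S}$.

We claim that the following can be arranged in addition.
\begin{enumerate}
\item[(d)] For $v\in Q_N$, the matrices $\alpha_v\bar r_T(\Frob_v)$ and $\beta_v\bar r_T(\Frob_v)$ have no common eigenvalue.
\end{enumerate}
Since $u\notin S$, the Chebotarev theorem allows us to multiply the prescribed Frobenius element by any element of inertia at $u$. Let $\gamma\in\GL_m(\overline\F_p)$ be its image under $\bar r_T$, and put $\mu=\alpha_v/\beta_v$. For $t=\diag(t_1,\dots,t_m)$, let $\mathcal R(t)$ be the resultant of the characteristic polynomials of $\gamma t$ and $\mu\gamma t$.

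The polynomial $\mathcal R$ is non-zero. To see this, give the $t_i$ valuations that are linearly independent over $\Q$. The $j$-th coefficient of the characteristic polynomial of $\gamma t$ is zero or has the valuation of a product of $j$ distinct $t_i$. So no three points of the Newton diagram are collinear. Two eigenvalues of equal valuation therefore have a ratio that reduces to a root of unity of order at most $m$, and this is not $\mu$.

Now $\mathcal R$ has degree at most $2m$ in each variable. So $\mathcal R(z,z^{2m+1},\dots,z^{(2m+1)^{m-1}})$ is a non-zero polynomial of degree less than $\ell$. It is non-zero at some $\ell$-th root of unity. In view of \eqref{E:inertia}, this proves the claim.

\emph{Step 3: forms of rank $2m$.}
Take the definite unitary group of rank $2m$ for $L/F$ that is quasi-split at all finite places, as in \cite[\S\,4.1]{NT1}. Fix the weight given by $\rho'$. Fix a sufficiently small level at which $\rho'$ occurs, Iwahori above $p$ and hyperspecial at inert places. We may assume that this level is hyperspecial at $Q_N$. Let $M_0$ be the module of $\cO$-valued automorphic forms, localized at $\bar\rho$.

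At $v\in Q_N$, replace the level by the subgroup of the parahoric of type $(m,m)$ on which the ratio of the determinants of the two diagonal blocks is trivial in $\Delta_N$. The Hecke algebra of the Levi subgroup acts on the resulting module, and the invariants of a local representation are identified with those of its Jacquet module; cf.\,\cite[\S\,5]{Th1}. Localize at $\bar\rho$, and also at the ideal that assigns the two sets of eigenvalues in (d) to the two blocks. Call the result $M_N$. It is free over $\cO[\Delta_N]$ because the level is small.

By (d), and because $v$ has norm $1$ modulo $p$, no character in the cuspidal support of one block is linked to a character in the other. So a local representation contributing to $M_N$ is irreducibly induced from the two blocks. The blocks are twists of spherical representations by $\xi\circ\det$ and $\xi^{-1}\circ\det$, where $\xi$ is a character of $\Delta_N$, and the local contribution is a line. Let $\mathfrak a$ denote the augmentation ideal. It follows that $(M_N/\mathfrak a)[1/p]\simeq M_0[1/p]$ as Hecke modules.

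Consider the Galois representations of the eigenforms in $M_N$, together with the $r\otimes r_T$ for the eigenforms $r$ of $\T_N$. Each comes with a character of $\Delta_N$. In the product of their coefficient rings, let $\mathcal P_N$ be the $\cO[\Delta_N]$-algebra generated by the coefficients of the characteristic polynomials. It carries a determinant of $G_L$ in the sense of Chenevier, acts on $M_N$, and maps to $\T_N$. Twisting gives compatible actions of $\mathcal X$ on all three. The number of topological generators of $\mathcal P_N$ is bounded independently of $N$ \cite[\S\,2]{NT1}.

Let $\mathcal P$ be the ring of \cite[\S\,2.19]{NT1}. It classifies the conjugate self-dual determinants lifting $\bar\rho$ that are unramified outside the fixed level and semistable above $p$, with Hodge--Tate weights in a fixed interval. We claim that $\mathcal P_N/\mathfrak a$ is a quotient of $\mathcal P$. Only ramification at $v\in Q_N$ is in question. By (d) and Hensel's lemma, there is a polynomial $e$ in a Frobenius lift, with coefficients in $\mathcal P_N$, that projects each of our representations onto its first block. Let $\tau$ be an element of inertia, with image $[\tau]\in\Delta_N$. Then
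\[
(\tau-[\tau])e+(\tau-[\tau]^{-1})(1-e)
\]
acts as zero in each of them, so it lies in the kernel of the determinant. Modulo $\mathfrak a$ it is $\tau-1$. This proves the claim.

\emph{Step 4: conclusion.}
Patch along the same ultrafilter as in (c). We obtain a complete Noetherian local algebra $\mathcal P_\infty$ over $S_\infty=\cO[[\Z_p^h]]$, a map $\mathcal P_\infty\to\T_\infty$, and a $\mathcal P_\infty$-module $M_\infty$ that is finite free over $S_\infty$. All are equivariant for $\mathcal X$. The ring $\mathcal P_\infty/\mathfrak a$ is a quotient of $\mathcal P$, and $(M_\infty/\mathfrak a)[1/p]$ has the same support as $M_0[1/p]$.

Let $x,x'$ be the points of ${\rm Spec}\,\T_\infty[1/p]$ given by $\pi,\pi'$, and let $y,y'$ be their images in ${\rm Spec}\,\mathcal P_\infty$. The representation $\rho'$ is automorphic, and it is irreducible on $G_{L(\zeta_{p^\infty})}$ because it is irreducible on every open subgroup. Its adjoint Bloch--Kato Selmer group therefore vanishes \cite{NT1,Th2}, and so the local ring of $\mathcal P$ at $y'$ is a field \cite[\S\,2]{NT1}.

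Thus the maximal ideal of $(\mathcal P_\infty)_{y'}$ has $h$ generators, while $(M_\infty)_{y'}$ is non-zero of depth $h$. It follows that this local ring is regular and that the module is faithful. Hence the unique component through $y'$ lies in the support of $M_\infty$. So does the image of any component of ${\rm Spec}\,\T_\infty[1/p]$ through $x'$. The support is stable under $\mathcal X$, so by (c) it contains $y$. Since $\mathfrak a$ vanishes at $y$, this point is in the support of $M_0$. Therefore $\rho$ is automorphic.
\end{proof}

\subsection{Connectedness}

Let $S_0$ be a finite set of rational primes containing $2$ and $3$. Let $q_1,q_2$ be places of $F$ and $\ell_1,\ell_2$ primes, subject to the following conditions.
\begin{enumerate}
\item[(C1)] The number of places of $F$ above $S_0\cup\{\infty\}$ is even. Every place above a prime $p\notin S_0$ has ramification index $e$ with $2e<p-1$.
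\item[(C2)] The primes $\ell_1,\ell_2$ and the residue characteristics of $q_1,q_2$ are distinct and outside $S_0$. Each $\ell_i$ is unramified in $F$ and greater than $2m+5$, and $Nq_i\equiv-1\pmod{\ell_i}$.
\item[(C3)] Some finite place $v_0\ne q_1,q_2$, not above $S_0$, satisfies $Nv_0+1<\min(\ell_1,\ell_2)$.
\item[(C4)] Let $E_0$ be the compositum of the quadratic extensions of $F$ unramified outside $S_0\cup\{\infty\}$. Define $E_1$ in the same way, allowing ramification at $q_1$ as well. Then $q_1$ splits in $E_0$, and $q_2$ splits in $E_1$.
\end{enumerate}
Fix tame inertial characters $\chi_i$ of order $\ell_i$ at $q_i$. Let $\mathcal S$ be the set of newforms of parallel weight two and trivial central character that are unramified twists of Steinberg above $S_0$, have the supercuspidal inertial type $\chi_i\oplus\chi_i^{-1}$ at $q_i$, and are unramified elsewhere.

\begin{prop}\label{P:conn}
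Any two members of $\mathcal S$ are joined by a chain of safe congruences.
\end{prop}

\begin{proof}
\emph{Every congruence in $\mathcal S$ is safe.}
Let $p$ be its characteristic and $\bar r$ the residual representation. Put $i=2$ if $p=\ell_1$ or $q_1\mid p$, and $i=1$ otherwise. Then $\bar r$ is irreducible on the decomposition group at $q_i$, and its projective image contains an element of order $\ell_i$. By Dickson's classification, the condition on the image holds unless $\bar r$ is induced from a quadratic extension $E/F$. In that case $q_i$ cannot split in $E$.

Such an $E$ is unramified at $q_j$ when $q_j\nmid p$, because inertia there has odd order. It is also unramified at each $v\mid p$ other than $q_1,q_2$ and the places above $S_0$. Otherwise inertia at $v$ would act by two characters whose ratio has order exactly two. By Raynaud's theorem \cite[\S\,3.4]{Ray}, that ratio is a product of fundamental characters with exponents between $-e$ and $e$. As $2e<p-1$, its square is trivial only if all the exponents vanish.

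So (C4) shows that $q_i$ splits in $E$, except possibly when $q_2\mid p$. In that case we argue as follows. Since $q_1$ splits in $E_0$, class field theory gives $\alpha\in F^\times$ that is a square at all places above $S_0\cup\{\infty\}$ and has odd valuation only at $q_1$. As $F(\sqrt\alpha)\subset E_1$, it is also a square at $q_2$. The product formula for the character of $E/F$, evaluated at $\alpha$, shows that $q_1$ splits in $E$. Thus $\bar r$ is not induced.

Above $S_0$ all members of $\mathcal S$ are Steinberg, and at $q_j$ none is potentially ordinary. At the other places above $p$ we have $e<p-1$. There finite flat models are unique, so ordinarity is determined by $\bar r$.

\emph{The congruences connect $\mathcal S$.}
Let $D$ be the quaternion algebra over $F$ ramified exactly at $q_1$, $q_2$ and the places above $S_0\cup\{\infty\}$. Let $U=\widehat{\cO}_D^\times$. Regard $\chi=\chi_1\chi_2$ as a character of $U$, through the residue fields of $D$ at the $q_i$. By the Jacquet--Langlands correspondence, $\mathcal S$ is the set of Hecke eigensystems in
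\[
\mathcal M=\{\phi:D^\times\backslash D_f^\times/\A_{F,f}^\times\to\C\ \mid\ \phi(gu)=\chi(u)\phi(g)\text{ for }u\in U\}.
\]
Let $X=D^\times\backslash D_f^\times/\A_{F,f}^\times U$. The stabilizers have order prime to $\ell_1\ell_2$, since $\zeta_{\ell_i}+\zeta_{\ell_i}^{-1}\notin F$. So $\mathcal M$ has an orthogonal basis $(\delta_x)_{x\in X}$, where $\delta_x$ is supported on $x$ and equals $1$ at a representative. The Hecke operators $T_v$ at unramified places are self-adjoint, and their matrix entries are sums of $\ell_1\ell_2$-th roots of unity.

If the congruences did not connect $\mathcal S$, the algebra $\overline\Z[T_v]\subset{\rm End}(\mathcal M)$ would contain an idempotent $e\ne0,1$. It is an orthogonal projection, and so are its Galois conjugates, which act on the spaces for the conjugates of $\chi$. Each diagonal entry of $e$ is therefore an algebraic integer with all conjugates in $[0,1]$. Such a number is $0$ or $1$. Hence $e$ is multiplication by the characteristic function of a subset $Y\subset X$.

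A non-empty sum of fewer than $\min(\ell_1,\ell_2)$ roots of unity of order dividing $\ell_1\ell_2$ is non-zero. This follows from the irreducibility of the $\ell_2$-th cyclotomic polynomial over $\Q(\zeta_{\ell_1})$ and of the $\ell_1$-th over $\Q$. By (C3), the entry of $T_{v_0}$ at any pair of $v_0$-neighbors is therefore non-zero. Since $e$ commutes with $T_{v_0}$, the set $Y$ is closed under passing to neighbors. By strong approximation, $Y$ is a union of fibers of the reduced norm $X\to{\rm Cl}^+(F)/2$.

Take an eigenform supported on $Y$. It is not of CM type, so its $T_v$-eigenvalue is non-zero for a set of $v$ of density one. The norm of its support is stable under the classes of these $v$, and hence is all of ${\rm Cl}^+(F)/2$. Thus $Y=X$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T:tensor}}

We may assume that $T$ is cuspidal. The case where $f$ has CM follows from automorphic induction, so assume that it does not. Suppose that $k=\Q$. If $T$ is induced from $K$, we induce the result over $K$. Otherwise we descend it, using the irreducibility established below. So let $k=K$.

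\emph{Step 1.}
By \cite[Theorem 1.7]{PT}, $r_T$ is irreducible for a set of primes $\ell$ of positive density. By Lemma \ref{L:irr} and (L3), we can choose a large $\ell$ at which (L1) applies to $r_f\otimes r_T$ and $\bar r_f$ has non-solvable image. The form $f$ is congruent modulo $\ell$ to a newform $f_0$ of weight two, which is non-CM and potentially Barsotti--Tate at $\ell$.

Make a base change, linearly disjoint from the residual fields, after which $\bar r_T$ is trivial above $\ell$, and the ramified and $\ell$-adic places split in $L/F$. By (L2), $T$ is then congruent to a large representation $T_1$ that is potentially diagonalizable above $\ell$. By (L1), it suffices to prove that $r_{f_0}\otimes r_{T_1}$ is automorphic. This can now be checked after any base change. So we pass to a field $F_0$ over which $f_0$ has trivial central character.

Let $\theta$ be a CM newform of weight two and trivial character, whose CM field is not contained in $F_0K$. Then $r_\theta\otimes r_{T_1}$ is regular and irreducible, and it is automorphic by automorphic induction.

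\emph{Step 2.}
Let $S_0$ consist of the primes dividing $6$, the discriminant of $F_0$, or the levels of $f_0$ and $\theta$. Fix a finite place $v_0$ of $F_0$ not above $S_0$. Choose a large prime $\ell_1$ that splits completely in $F_0K$, in the CM field of $\theta$, and in the Hecke fields of $f_0$ and $\theta$. We may assume that (L1) applies at $\ell_1$ to both tensor products, and that $\bar r_{f_0}(G_{F_0})=\GL_2(\F_{\ell_1})$.

We next make a base change $F/F_0$ after which $\bar r_{f_0}$ and $\bar r_\theta$ are trivial above $S_0$. We construct it by the Grunwald--Wang theorem, one step of prime degree at a time, and end with a quadratic step split above $S_0$. The degree $d=[F:\Q]$ then depends only on the local data. Without changing $d$, we may require any given finite set of places outside $S_0$ to split. We require this of $v_0$, of the places above $\ell_1$, and of the places above the primes $p\le2d+1$ outside $S_0$. We also require it of enough further places to preserve the residual images. Then (C1) holds.

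Since $\ell_1$ splits in the CM field, there is an element $\tau$ of inertia above $\ell_1$ such that $\bar r_\theta(\tau)$ has eigenvalues $1$ and $\sqrt{-1}$. The group $\SL_2(\F_{\ell_1})$ is perfect, whereas $\bar r_\theta$ has solvable image. So we can modify $\tau$ in $G_F$, without changing $\bar r_\theta(\tau)$, so that $\bar r_{f_0}(\tau)$ has these eigenvalues too. Choose a place $q_1$ of degree one and large norm whose Frobenius acts as $\tau^2$ on both residual representations and on $E_0$. Then $q_1$ splits in $E_0$, both traces at $q_1$ vanish, and $Nq_1\equiv-1\pmod{\ell_1}$.

Both residual representations now have Steinberg lifts above $S_0$, and lifts of type $\chi_1\oplus\chi_1^{-1}$ at $q_1$. We use the theorem on lifts of prescribed type \cite[Corollary 3.1.7]{Ge2}, \cite[Theorem 7.2.1]{Sn}, together with \cite{Ki1}. For $\ell>5$, it lets us change the local components of a weight two form, at finitely many places away from $\ell$, to those of any local lifts with the same determinant, provided that the residual representation is irreducible on $G_{F(\zeta_\ell)}$. We obtain forms $\pi_1\equiv f_0$ and $\pi_1'\equiv\theta$ modulo $\ell_1$ that have these types and are unramified elsewhere.

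\emph{Step 3.}
Choose a large prime $\ell_2\equiv3\pmod4$ such that $Nq_1$ is not a square modulo $\ell_2$, and such that (L1) applies at $\ell_2$ to $r_{\pi_1}\otimes r_{T_1}$ and $r_{\pi'_1}\otimes r_{T_1}$. The group ${\rm Gal}(E_1/E_0)$ is generated by inertia at $q_1$. So there is a Frobenius lift $\phi$ at $q_1$ that is trivial on $E_1$. The odd power $\phi^{(\ell_2-1)/2}$ has trace zero in $r_{\pi_1}$ and $r_{\pi'_1}$, and its cyclotomic character is $-1$ modulo $\ell_2$.

Choose $q_2$ whose Frobenius acts as this element on $E_1$ and on both representations modulo $\ell_2$. Conditions (C1)--(C4) now hold. As in Step 2, there are $\pi_2,\pi'_2\in\mathcal S$ congruent modulo $\ell_2$ to $\pi_1,\pi'_1$.

Automorphy of the tensor product with $r_{T_1}$ passes from $\theta$ to $\pi'_1$ and then to $\pi'_2$, by (L1). It passes from $\pi'_2$ to $\pi_2$ by Propositions \ref{P:conn} and \ref{P:FLT}. Finally it passes to $\pi_1$ and then to $f_0$, again by (L1). This proves the theorem. \qed

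\end{document}
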